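\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\par\vspace{1ex}\emph{\textbf{#1}}}

\theoremstyle{plain}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Large deviations and product regions]{Large deviations and product regions in nonpositive curvature}
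\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed nonpositively curved manifold, of any dimension, with hyperbolic fundamental group. We prove that the Liouville measure and the measure of maximal entropy of the geodesic flow satisfy the level-2 large deviations principle with the usual rate function if and only if no open subset of the universal cover is a Riemannian product with a complete factor. The same condition characterizes specification, approximation by horseshoes, and density of ergodic measures. The result extends to many manifolds containing flats, and we characterize specification for all rank one manifolds. The main step is a local rank rigidity theorem.
\end{abstract}

\maketitle

\section{Introduction}

We ask when a geodesic flow in nonpositive curvature obeys the same large deviations principle as an Anosov flow. Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$, nonpositive curvature and rank one, and $X$ is its universal cover. A \emph{product region} is a nonempty open subset of $X$ isometric to a Riemannian product $N\times B$, where $N$ is complete and both factors have positive dimension. Our main result is the following. (The remaining terms are defined in \S\ref{sec:defs}.)

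\begin{thma}\label{thm:main}
Suppose that
\begin{itemize}
\item[\textbf{[H]}] for every $\xi\in\partial X$, the geodesics ending at $\xi$ which bound no flat half-plane have dense union in $X$.
\end{itemize}
Then the following are equivalent.
\begin{enumerate}
\item $X$ contains no product region.
\item The Liouville measure satisfies the level-2 large deviations principle with the rate function
\begin{equation}\label{eqn:rate}
q^\ph(\mu)=\begin{cases}h(\mu)+\int\ph\,d\mu-P(\ph)&\text{if $\mu$ is invariant},\\-\infty&\text{otherwise},\end{cases}
\end{equation}
where $\ph=\ph^u$ is the geometric potential.
\item The measure of maximal entropy satisfies this principle with rate function $q^0$.
\item If $\ph$ is H\"older or a multiple of $\ph^u$, and $P(\Sing,\ph)<P(\ph)$, then its equilibrium state satisfies this principle with rate function $q^\ph$.
\item For every invariant measure $\mu$ and $\delta>0$, every neighborhood of $\mu$ contains an ergodic measure $\nu$ with $h(\nu)>h(\mu)-\delta$ which is supported on a compact uniformly hyperbolic set.
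\item The ergodic measures are dense in the invariant measures.
\item The geodesic flow has the specification property.
\end{enumerate}
\end{thma}

Condition [H] is automatic when $\pi_1(M)$ is Gromov hyperbolic, since $X$ then has no flat half-planes. So is rank one, by \cite{BBE}. In particular the theorem covers every nonpositively curved metric on every closed manifold that admits a negatively curved one. We assume nothing about the number or dimension of the flat strips, or about the size of the singular set.

Climenhaga, Thompson and Yamamoto \cite{CTY} obtained the principle with rate function \eqref{eqn:rate} for shift spaces from three ingredients: specification on a collection of good words, Gibbs bounds, and the possibility of approximating every word by a good one. They proposed carrying this method over to non-symbolic systems. For rank one geodesic flows the first two ingredients were supplied in \cite{BCFT,CT}. Theorem~\ref{thm:main} says that, under [H], a product region is the only obstruction to the third.

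Coud\`ene and Schapira \cite{CS14} proved (1)$\Leftrightarrow$(6) for orientable surfaces, where a product region is a flat strip. They asked what happens when there are flat strips of intermediate dimension. Theorem~\ref{thm:main} answers their question for all manifolds satisfying [H]. For specification we obtain a criterion valid in complete generality.

\begin{thma}\label{thm:spec}
The following are equivalent.
\begin{enumerate}
\item The geodesic flow has the specification property.
\item $X$ satisfies \textup{[H]} and contains no product region.
\item[\textbf{[R]}] For every $\xi\in\partial X$, the rank one geodesics ending at $\xi$ have dense union in $X$.
\end{enumerate}
\end{thma}

\subsection*{A local rigidity theorem}
The rank rigidity theorem assumes that all geodesics have higher rank. The failure of [R] gives much less: an open family of higher rank geodesics ending at a \emph{single} point. This family has Liouville measure zero, and its geodesics need not be recurrent. The heart of the paper is that it still forces a splitting.

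\begin{thma}\label{thm:rigid}
Suppose that \textup{[H]} holds and \textup{[R]} fails. Then $X$ contains a product region. Moreover, some invariant measure has a neighborhood which contains the empirical measure of no orbit segment.
\end{thma}

We first organize the given geodesics into a family of asymptotic convex sets $\RR\times Y$, which we call a slab. Slabs whose section $Y$ is as large as possible cannot separate while they make a small angle. We use this to prove that a maximal slab can be reversed, so that the flat strips persist along unstable horospheres as well as stable ones. The two families together produce the complete factor $N$.

We leave two questions open. We do not know whether the failure of [H] always produces a product region. We also do not decide whether, when there is a product region, a large deviations principle holds with some other rate function.

\subsection*{Relation to earlier work}
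Large deviations for uniformly hyperbolic systems are classical \cite{Ki,Yo}, and the passage from orbit gluing to the lower bound follows \cite{EKW,PS,CTY}. Geodesic flows on CAT($-1$) spaces are treated in \cite{CLT}. Upper bounds are known for closed geodesics in nonpositive curvature \cite{Po} and for maps with non-uniform specification \cite{CT}. Mamani \cite{Ma} proves a level-1 principle on visibility manifolds for observables that descend to an expansive factor.

Mella \cite{Me} proves, under an openness assumption, that ergodic measures are dense among the measures carried by his `weakly regular' vectors, and applies this to Heintze's example. His notion is close to [R], and the perturbation argument in \S\ref{sec:spec} is in the spirit of \cite{BCFT,Me}.

The idea of playing a flat strip of maximal width against a nearby one is due to Cao and Xavier \cite{CX}. It was extended to flat regions of full dimension in \cite{CLMT}. In our setting the strips may have positive codimension, and the complete factor has to be constructed. We also borrow the integration of parallel Jacobi fields from \cite{BBE}, the combination of stable and unstable variations from \cite{EH,Ba95}, and the comparison of crossing times from \cite{CS11}.

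\subsection*{Plan of the paper}
Definitions and background are in \S\ref{sec:defs}, and \S\ref{sec:conseq} lists reference measures and manifolds to which the results apply. In \S\ref{sec:pfs} we deduce Theorems~\ref{thm:main} and~\ref{thm:spec} from Theorem~\ref{thm:rigid}, which is proved in \S\ref{sec:rigid}. The examples are verified in \S\ref{sec:apps}. Lemmas stated without proof are proved in \S\ref{sec:lemmas}.

\section{Definitions}\label{sec:defs}

Let $\Gamma$ be the deck group of $X$. We write $SM$ and $SX$ for the unit tangent bundles, $\pi$ for the footpoint map and $f_t$ for the geodesic flow. The geodesic of $v$ is $\gamma_v$, and for $v\in SX$ its endpoints are $v^\pm\in\partial X$. As in \cite{BCFT}, we use the Bowen balls
\[
B_t(v,\eps)=\{w\in SM\mid d(\gamma_v(s),\gamma_w(s))<\eps\text{ for }0\le s\le t+1\}.
\]

\subsection{Large deviations}
Let $\MMM$ be the space of Borel probability measures on $SM$ with the weak* topology. The empirical measure of an orbit segment is $\EEE_t(v)=\frac1t\int_0^t\delta_{f_sv}\,ds$.

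\begin{definition}
A measure $m\in\MMM$ satisfies the \emph{level-2 large deviations principle} with an upper semicontinuous rate function $q\colon\MMM\to[-\infty,0]$ if
\[
\varliminf_{t\to\infty}\frac1t\log m(\EEE_t^{-1}\UUU)\ge\sup_\UUU q
\quad\text{and}\quad
\varlimsup_{t\to\infty}\frac1t\log m(\EEE_t^{-1}\mathcal F)\le\sup_{\mathcal F}q
\]
for all open $\UUU\subset\MMM$ and all closed $\mathcal F\subset\MMM$.
\end{definition}

We write $h$ for entropy and $P$ for pressure. Entropy is upper semicontinuous, since the flow is entropy expansive \cite{Kn}. For continuous $\ph$ we put $\Phi(v,t)=\int_0^t\ph(f_sv)\,ds$, and we let $\Var(\ph,\eps)$ be the supremum of $|\ph(v)-\ph(w)|$ over $w\in B_0(v,\eps)$.

\subsection{Geometry}
We recall some standard facts; see \cite{Ba95,BH}.

\begin{itemize}
\item[(F1)] Let $b_\xi$ be a Busemann function of $\xi\in\partial X$. The unit vector field $V(\cdot,\xi)=-\nabla b_\xi$ is $C^1$, and its flow $\phi_t=\phi_t^\xi$ on $X$ is $1$-Lipschitz for $t\ge0$. Along a geodesic from $\eta$ to $\xi$, the angle between $\xi$ and any $\zeta\in\partial X$ is nondecreasing. It tends to $0$ as $t\to-\infty$ if some geodesic joins $\eta$ to $\zeta$.

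\item[(F2)] Let $U^s_v\le0\le U^u_v$ be the second fundamental forms of the horospheres of $v$. The kernel $D(v)\subset v^\perp$ of $U^u_v-U^s_v$ consists of the initial values of the normal parallel Jacobi fields. The \emph{rank} $1+\dim D(v)$ is upper semicontinuous. Vectors of rank one are \emph{regular}, and the others form the set $\Sing$.

\item[(F3)] The union $\Pi(v)$ of the geodesics parallel to $\gamma_v$ is closed and convex. It splits as $\RR\times Y(v)$, where $Y(v)$ is the section through $\pi v$. The map $v\mapsto Y(v)$ is upper semicontinuous, and the tangent cone of $Y(v)$ at $\pi v$ lies in $D(v)$. The set $Y(v)$ is compact if and only if $\gamma_v$ bounds no flat half-plane.

\item[(F4)] If $Y(v)$ is compact, then $v^-$ and $v^+$ have neighborhoods in $X\cup\partial X$ such that each point of the first is joined to each point of the second by a geodesic, and all such geodesics meet a fixed compact set \cite[Lemma III.3.1]{Ba95}.

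\item[(F5)] Regular closed geodesics exist, and every leaf of the horospherical foliations $W^s$ and $W^u$ is dense in $SM$ \cite{Ba82}.

\item[(F6)] A closed convex set $Y\subset X$ is a totally geodesic submanifold $\inte Y$ together with a boundary $\partial Y$. At a boundary point the tangent cone lies in a half-space of its span \cite{CG}. Consequently, suppose that $Y_j\to Y$ in the Hausdorff sense on compact sets, that all these sets have the same dimension, and that $Y_j\ni y_j\to y$. Then $d(y_j,\partial Y_j)\to d(y,\partial Y)$. If $Y$ is compact, the volumes converge too.
\end{itemize}

The geometric potential is the continuous function $\ph^u$ whose integral along an orbit segment of length $t$ is $-\log\det(df_t|_{TW^u})$. It satisfies $P(\ph^u)=0$. We need three further facts.

\begin{lemma}\label{lem:rank}
The rank of $V(z,v^+)$ is the same for all $z\in\inte\Pi(v)$.
\end{lemma}

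\begin{lemma}\label{lem:smooth}
Near any $v\in SX$ there is a smooth family of subspaces $\hat D(w)\subset w^\perp$ such that $\hat D(w)=D(w)$ whenever $w$ has the same rank as $v$.
\end{lemma}

\begin{lemma}\label{lem:vis}
Let $v\in SX$ be forward recurrent modulo $\Gamma$, with $Y(v)$ compact. Let $K\subset X\cup\partial X$ be a compact set not containing $v^+$. Then $\angle_{\gamma_v(t)}(v^+,\zeta)\to\pi$ as $t\to\infty$ for each $\zeta\in K$. Every point of $K$ is joined to $v^+$ by a geodesic, and all such geodesics meet a fixed compact subset of $X$.
\end{lemma}

\subsection{Specification}
\begin{definition}
A collection of orbit segments has \emph{specification} if for every $\eps>0$ there is $\tau$ with the following property. Given segments $(v_1,t_1),\dots,(v_l,t_l)$ in the collection and times with $T_{j+1}-T_j\ge t_j+\tau$, there is $w$ such that $f_{T_j}w\in B_{t_j}(v_j,\eps)$ for all $j$. The flow has specification if the collection of all orbit segments does.
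\end{definition}

Let $\lambda(v)$ be the least of the eigenvalues of $U^u_v$ and $-U^s_v$. This function is continuous and satisfies $\lambda(-v)=\lambda(v)$. It vanishes on $\Sing$ and is positive on regular closed geodesics.

\begin{theorem}[{\cite[Theorem 4.1]{BCFT}}]\label{thm:BCFTspec}
For every $c>0$, the orbit segments that begin and end in $\{\lambda\ge c\}$ have specification.
\end{theorem}

We call a compact invariant set \emph{good} if each of its orbits meets $\{\lambda>0\}$. By compactness, its orbits then visit some set $\{\lambda\ge c\}$, $c>0$, with bounded gaps. Since $\lambda$ bounds the rates of expansion and contraction from below, good sets are uniformly hyperbolic.

\subsection{Gibbs bounds}
\begin{definition}
A measure $m\in\MMM$ is \emph{weakly Gibbs} for $\ph$ if the following hold for every $\delta>0$. First, there is $\eps>0$ such that for all large $t$,
\begin{equation}\label{eqn:upperG}
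m(B_t(v,\eps))\le e^{\Phi(v,t)-tP(\ph)+\delta t}\quad\text{for all }v\in SM.
\end{equation}
Second, for every good set $\Lambda$, every $\eps>0$ and all large $t$,
\begin{equation}\label{eqn:lowerG}
m(B_t(v,\eps))\ge e^{\Phi(v,t)-tP(\ph)-\delta t}\quad\text{for all }v\in\Lambda.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:Liouville}
The Liouville measure is weakly Gibbs for $\ph^u$.
\end{lemma}

\section{Consequences of Theorem~\ref{thm:main}}\label{sec:conseq}

\subsection{Equilibrium states}
Let $\GGG(c)$ consist of the orbit segments for which the average of $\lambda$ over every initial and every terminal subsegment is at least $c$.

\begin{theorem}[{\cite[Theorems A and B and \S6]{BCFT}, \cite[\S4]{CT}}]\label{thm:BCFT}
Let $\ph$ be H\"older or a multiple of $\ph^u$, with $P(\Sing,\ph)<P(\ph)$. This includes $\ph=0$. Then $\ph$ has a unique equilibrium state $m_\ph$. For all sufficiently small $c>0$, and then all sufficiently small $\eps>0$, there is $Q$ such that for all large $t$,
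\begin{align*}
m_\ph(B_t(v,\eps))&\le Qe^{\Phi(v,t)-tP(\ph)+t\Var(\ph,\eps)}&&\text{for all }v,\\
m_\ph(B_t(v,\eps))&\ge Q^{-1}e^{\Phi(v,t)-tP(\ph)}&&\text{if }(v,t)\in\GGG(c).
\end{align*}
\end{theorem}

It follows that $m_\ph$ is weakly Gibbs for $\ph$. Indeed, a segment in a good set can be prolonged by a bounded time at each end so that it begins and ends where $\lambda$ exceeds a fixed positive constant. It makes such visits with bounded gaps, so it lies in $\GGG(c)$ for a fixed small $c$.

\subsection{Examples}
In the following cases there is no need to check [H].

\begin{theorem}\label{thm:examples}
Statements \textup{(2)--(7)} of Theorem~\ref{thm:main} hold in each of these situations.
\begin{enumerate}
\item $\pi_1(M)$ is hyperbolic, or hyperbolic relative to virtually abelian subgroups, and $X$ has no product region.
\item The metric is real analytic.
\item The points where all sectional curvatures are negative are dense.
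\end{enumerate}
\end{theorem}

By the contraction principle, the time averages of every continuous observable then satisfy a level-1 principle.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:spec}}\label{sec:pfs}

\subsection{Specification}\label{sec:spec}

\begin{proposition}\label{prop:spec}
The flow has specification if and only if \textup{[R]} holds.
\end{proposition}

\begin{proof}
Assume [R], so that regular vectors are dense in every leaf of $W^s$ and of $W^u$. Choose $c>0$ with $O=\{\lambda>2c\}$ nonempty, and let $\eps$ be small. We claim that there is $\tau$ such that every disc $W^u_\eps(v)$ contains a vector that enters $O$ at some time in $[0,\tau]$.

Take a small disc $\Delta$ inside $W^u_\eps(v)$ centered at a regular vector $v'$, and lift it to $SX$. For $w\in\partial\Delta$, the function $d(\gamma_{v'}(t),\gamma_w(t))$ is nondecreasing. It is unbounded, because $v'$ bounds no flat strip. By compactness it tends to infinity uniformly in $w$. So $f_t\Delta$ contains arbitrarily large unstable discs, and by (F5) it meets $O$ for some $t>0$. The same $t$ works for vectors near $v$, and the claim follows by compactness. The corresponding statement holds for $W^s$ in negative time.

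Given a segment $(v,t)$, choose $v_1\in W^s_\eps(v)$ and $s_1\in[0,\tau]$ with $f_{-s_1}v_1\in O$. Then choose $w$ and $s_2\in[0,\tau]$ with
\[
f_{t+1}w\in W^u_\eps(f_{t+1}v_1),\qquad f_{t+1+s_2}w\in O.
\]
The geodesics $\gamma_w$ and $\gamma_{v_1}$ are $\eps$-close on $(-\infty,t+1]$. Hence $w\in B_t(v,3\eps)$, and $\lambda(f_{-s_1}w)>c$ since $\eps$ is small. Thus every segment is shadowed by the middle of a boundedly longer one with both ends in $\{\lambda\ge c\}$. Theorem~\ref{thm:BCFTspec} now gives specification.

Conversely, assume specification, and let $v$ be the projection of $V(x,\xi)$ to $SM$. Fix a regular $u$, and take $\eps$ less than the injectivity radius and so small that the closure of $B_0(u,\eps)$ is regular. For each $t$ there is $w_t\in B_t(v,\eps)$ with $f_{-\tau}w_t\in B_0(u,\eps)$. A limit of the $w_t$ is regular, and it lifts to a vector $V(x',\xi)$ with $d(x,x')\le\eps$.
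\end{proof}

\subsection{Horseshoes}

\begin{proposition}\label{prop:horseshoe}
Suppose that the flow has specification. Let $\mu$ be invariant, let $\UUU\subset\MMM$ be a neighborhood of $\mu$, and let $\delta>0$. Then there are a good set $\Lambda$ and $\eps>0$ such that for all large $t$ we have $\EEE_t(\Lambda)\subset\UUU$, and $\Lambda$ contains a $(t,\eps)$-separated set with at least $e^{t(h(\mu)-\delta)}$ elements.
\end{proposition}

\begin{proof}
Use the Kantorovich metric on $\MMM$, and let $\UUU$ contain the ball of radius $5\kappa$ about $\mu$. By ergodic decomposition there are ergodic measures $\mu_1,\dots,\mu_l$, possibly repeated, whose average is $\kappa$-close to $\mu$ and has entropy greater than $h(\mu)-\delta/4$. By the Birkhoff and Brin--Katok theorems \cite{BK}, for small $\eps$ and all large $T$ there are $(T,3\eps)$-separated sets $E_i$ such that $\#E_i\ge e^{T(h(\mu_i)-\delta/4)}$ and $\EEE_T(v)$ is $\kappa$-close to $\mu_i$ for $v\in E_i$. Take $\eps$ so small that $\eps$-shadowing moves empirical measures by less than $\kappa$, and that $\lambda>0$ on some closed ball $\overline B_0(u,\eps)$. Let $\tau$ be the transition time for $\eps$, and put $L=lT+(l+1)\tau$.

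Let $\Lambda_0$ be the set of $w$ such that, for all $j\in\ZZ$ and $1\le i\le l$,
\[
f_{jL}w\in\overline B_0(u,\eps),\qquad f_{jL+i\tau+(i-1)T}w\in\bigcup_{v\in E_i}\overline B_T(v,\eps).
\]
Then $\Lambda=\bigcup_{0\le s\le L}f_s\Lambda_0$ is a good set. If $T$ is large compared with $\tau$, each period of an orbit in $\Lambda_0$ has empirical measure $4\kappa$-close to $\mu$. This gives the first assertion. By specification and compactness, every choice of elements of the $E_i$ in every period is realized. So $\Lambda_0$ contains a $(jL,\eps)$-separated set with $\prod_i(\#E_i)^j$ elements, which gives the second assertion when $T$ is large.
\end{proof}

By the variational principle, $\Lambda$ carries an ergodic measure of entropy greater than $h(\mu)-2\delta$, and this measure lies in $\overline\UUU$. So specification implies statement (5) of Theorem~\ref{thm:main}.

\subsection{Upper bound}
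Let $m$ be weakly Gibbs for $\ph$. Cover $SM$ by the Bowen balls about a maximal separated set and apply \eqref{eqn:upperG}. This shows that for every continuous $\psi$,
\[
\varlimsup_{t\to\infty}\frac1t\log\int e^{\int_0^t\psi(f_sv)\,ds}\,dm(v)\le P(\ph+\psi)-P(\ph).
\]
Let $\mu$ be invariant. Since entropy is affine and upper semicontinuous, $h(\mu)=\inf_\psi(P(\psi)-\int\psi\,d\mu)$, as in \cite[Theorem 9.12]{Wa}. Given $\delta>0$, we can therefore choose $\psi$ with
\[
P(\ph+\psi)-P(\ph)-\int\psi\,d\mu<q^\ph(\mu)+\delta.
\]
By Chebyshev's inequality, the set $\UUU=\{\nu\mid\int\psi\,d\nu>\int\psi\,d\mu-\delta\}$ satisfies $\varlimsup\frac1t\log m(\EEE_t^{-1}\UUU)\le q^\ph(\mu)+2\delta$. A measure that is not invariant has a neighborhood that misses $\EEE_t(SM)$ for all large $t$. Covering a closed set by finitely many neighborhoods of these two kinds gives the upper bound.

\subsection{Lower bound}
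Suppose in addition that the flow has specification. Let $\UUU$ be open, let $\mu\in\UUU$ be invariant, and let $\delta>0$. Apply Proposition~\ref{prop:horseshoe} to a neighborhood of $\mu$ whose closure lies in $\UUU$ and on which $\int\ph\,d\nu>\int\ph\,d\mu-\delta$. For small $\eps'$, the balls $B_t(v,\eps')$ about the points of the separated set are disjoint and lie in $\EEE_t^{-1}\UUU$. By \eqref{eqn:lowerG},
\[
m(\EEE_t^{-1}\UUU)\ge e^{t(q^\ph(\mu)-3\delta)}
\]
for all large $t$. This is the lower bound.

\subsection{Completion of the proofs}
Condition [R] implies [H]. It also excludes a product region $N\times B$. Indeed, the slices $N\times\{y\}$ are complete, totally geodesic, and at bounded distance from one another. If $\xi$ is a point at infinity of one of them, every geodesic from the region to $\xi$ stays in a slice, and so has higher rank. Theorem~\ref{thm:spec} now follows from Proposition~\ref{prop:spec} and Theorem~\ref{thm:rigid}.

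In Theorem~\ref{thm:main} we therefore have (1)$\Leftrightarrow$(7). By Lemma~\ref{lem:Liouville}, Theorem~\ref{thm:BCFT} and the last three subsections, (7) implies (2), (4) and (5). Clearly (4)$\Rightarrow$(3) and (5)$\Rightarrow$(6).

If (1) fails, then [R] fails. Theorem~\ref{thm:rigid} gives an open set which contains an invariant measure but no empirical measure, and hence no ergodic measure. Since $q^\ph$ is finite on invariant measures, (2), (3) and (6) all fail.\qed

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

\step{Step 0: Slabs.} This step does not use [H].

\begin{definition}
Let $k\ge1$ and $\xi\in\partial X$. A \emph{$k$-slab directed at $\xi$} is a triple $(\Omega,Y,p)$ consisting of a closed convex set $Y\subset X$ of dimension $k$, a $1$-Lipschitz map $p\colon X\to Y$, and a connected component $\Omega$ of $p^{-1}(\inte Y)$, with the following property. For every $x\in\Omega$ there is an isometric embedding $F_x\colon\RR\times Y\to X$ such that
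\[
F_x(0,p(x))=x,\qquad p(F_x(t,y))=y,\qquad F_x(+\infty,y)=\xi.
\]
\end{definition}

We call the image of $F_x$ the \emph{strip} through $x$, the set $F_x(\{0\}\times Y)$ its \emph{section} through $x$, and $\rho(x)=d(p(x),\partial Y)$ the \emph{depth} of $x$. The open set $\Omega$ contains $F_x(\RR\times\inte Y)$ and the ball $B(x,\rho(x))$.

\begin{lemma}\label{lem:slab}
\textup{(a)} The embedding $F_x$ is unique and depends continuously on $x$. The map $(b_\xi,p)$ is a $C^1$ submersion on $\Omega$. Its level sets in $\Omega$ are connected, closed in $X$, and orthogonal to the strips.

\textup{(b)} Let $(\Omega_j,Y_j,p_j)$ be $k$-slabs directed at $\xi_j\to\xi$, and let $x_j\in\Omega_j$ tend to $x$, with depths bounded away from $0$. Identify $Y_j$ with the section through $x_j$. Then along a subsequence $Y_j\to Y$ and $p_j\to p$, where $(\Omega,Y,p)$ is a $k$-slab directed at $\xi$ with $x\in\Omega$. Each point of $\Omega$ lies in $\Omega_j$ for large $j$, and the strips through it converge.
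\end{lemma}

\begin{lemma}\label{lem:exist}
Suppose that $V(x,\xi)$ has rank $k+1\ge2$ for all $x$ in a nonempty open set $U$. Then for a dense set of $x\in U$ there is a $k$-slab whose sections are isometric to $Y(V(x,\xi))$.
\end{lemma}

\begin{proof}
Write $D(x)$, $Y(x)$ and $\Pi(x)$ for the objects attached to $V(x,\xi)$. The distribution $D$ is continuous on $U$, so every vector in $D(x)$ is tangent to a $C^1$ integral curve $c$ of $D$. The variation fields of the geodesics $t\mapsto\phi_t(c(s))$ are stable Jacobi fields with initial value in $D$, and so they are parallel. Hence these geodesics are parallel, and $c$ lies in $Y(x)$. By (F3) and (F6), $Y(x)$ has dimension $k$ and $x\in\inte Y(x)$.

The upper semicontinuous map $x\mapsto Y(x)$ is continuous at a residual set of points. Let $x_0$ be one of them, and put $\Pi_0=\Pi(x_0)$.

\emph{Claim: if $z_j\to z\in\inte\Pi_0$, then $\Pi(z_j)\to\Pi_0$.} Let $\Sigma$ be a small disc through $x_0$, transverse to $\Pi_0$ and of complementary dimension. For $x\in\Sigma$, the convex set $\Pi(x)$ meets $\Sigma$ only at $x$, by transversality. Choose linear isometries $I_x\colon T_{x_0}\Pi_0\to T_x\Pi(x)$ continuously in $x\in\Sigma$, with $I_{x_0}$ the identity. Write $z=\exp_{x_0}a_0$. By (F6), $\exp_x(I_xa)\in\Pi(x)$ for $(x,a)$ near $(x_0,a_0)$. Since distinct sets $\Pi(x)$ are disjoint, the map $(x,a)\mapsto\exp_x(I_xa)$ is injective there. It is open by invariance of domain. So $\Pi(z_j)=\Pi(x_j)$ with $x_j\to x_0$, which proves the claim.

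Choose $t_j\to\infty$ and $g_j\in\Gamma$ such that $g_j\phi_{-t_j}(x_0)\to x_\infty$ and $g_j\xi\to\xi_\infty$. Let $\mathrm{pr}\colon X\to\Pi_0\to Y(x_0)$ be the nearest point projection followed by projection to the section. Along a subsequence, the restrictions of $g_j\phi_{-t_j}$ to $Y(x_0)$ converge to an isometric embedding $\iota$, and the $1$-Lipschitz maps
\[
\iota\circ\mathrm{pr}\circ\phi_{t_j}\circ g_j^{-1}
\]
converge to a map $p\colon X\to Y:=\iota(Y(x_0))$. We have $p(x_\infty)=x_\infty\in\inte Y$.

Let $p(x)\in\inte Y$, and put $z_j=\phi_{t_j}(g_j^{-1}x)$. By (F1), the distances $d(\phi_{-t}z_j,\phi_{-t}x_0)$ are bounded uniformly for $t\le t_j$. So a subsequence of the $z_j$ converges to some $z\in\Pi_0$. Since $\iota(\mathrm{pr}\,z)=p(x)$, we have $z\in\inte\Pi_0$. By the claim, $Y(z_j)$ converges to the section of $\Pi_0$ through $z$, which we identify with $Y$ by $\iota\circ\mathrm{pr}$. The isometric embeddings
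\[
\RR\times Y(z_j)\to X,\qquad(t,y)\mapsto g_j\phi_{t-t_j}(y)
\]
then subconverge to a map $F_x$ as required for a slab directed at $\xi_\infty$.
\end{proof}

\step{Step 1: Maximal slabs.} From now on, [H] holds and [R] fails. For fixed $\xi$, every nonempty open subset of $X$ contains one on which the rank of $V(\cdot,\xi)$ is constant. So Lemma~\ref{lem:exist} shows that slabs exist. By [H], all slabs have compact sections.

Let $k$ be the largest integer for which a $k$-slab exists, and fix $r_0>0$ such that some $k$-slab has a point of depth at least $r_0$. Among the $k$-slabs with such a point, call those whose sections have the greatest volume \emph{maximal}. By Lemma~\ref{lem:slab}(b), (F6) and compactness of $M$, maximal slabs exist, and a limit of maximal slabs is maximal.

A point $x$ of a maximal slab, or the vector $V(x,\xi)$, is called \emph{tight} if $V(x,\xi)$ has rank $k+1$ and the strip through $x$ is all of $\Pi(V(x,\xi))$. By Lemma~\ref{lem:rank}, all interior points of that strip are then tight.

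\begin{lemma}\label{lem:tight}
Tight points are dense in every maximal slab. If two maximal slabs directed at $\xi$ have a common point, they have the same set $\Omega$ and the same strips.
\end{lemma}

\begin{proof}
On an open subset of $\Omega$ where the rank is constant, it equals $k+1$ by Lemma~\ref{lem:exist} and the choice of $k$. For a dense set of $x$ in that subset, $Y(V(x,\xi))$ is isometric to a section of a $k$-slab. It contains the section through $x$, so maximality of volume forces equality. Thus $x$ is tight.

At a common point that is tight for the first slab, the strip of the second is contained in that of the first. They are equal because their sections have the same volume. By continuity the strips, and hence the depths, agree on $\Omega\cap\Omega'$. Therefore this intersection is open and closed in both $\Omega$ and $\Omega'$.
\end{proof}

Let $Z\subset SX$ be the set of vectors $v=V(x,\xi)$ with $x$ in a maximal slab directed at $\xi$. By Lemma~\ref{lem:tight}, the set $\Omega(v)$, the section $S(v)$ through $x$ and the depth $\rho(v)$ depend only on $v$. By Lemma~\ref{lem:slab}(b), for each $s>0$ the set $Z_s=\{\rho\ge s\}$ is closed, and $S$ and $\rho$ are continuous on it. It is invariant under $\Gamma$ and under the flow. The comparison of volumes used above also shows:
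\begin{itemize}
\item[(P1)] If $v$ is tight and $w\in Z$ is parallel to $v$ or to $-v$, then the strip of $w$ is $\Pi(v)$.
\end{itemize}

For a compact convex set $Y$, let $o(Y)$ be the minimizer of $\int_Yd(\cdot,y)^2\,dy$. It lies in $\inte Y$, since at a boundary point the supporting half-space prevents the gradient from vanishing. It varies continuously with $Y$ when the dimension is fixed. Put
\[
C=\{v\in Z\mid\pi v=o(S(v))\}.
\]
The sections of maximal slabs form a compact family modulo $\Gamma$. Hence there is $r>0$ with $C\subset Z_r$, and $C$ is closed. We fix this $r$.

For $v\in C$, the \emph{core} $N(v)$ is the level set of $p$ in $\Omega(v)$ through $\pi v$, and $H(v)$ is its intersection with the stable horosphere of $v$. These are closed connected $C^1$ submanifolds of $X$, of dimensions $d+1$ and $d$, where $d=n-1-k$. Tight points are dense in them. They have the following properties.
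\begin{itemize}
\item[(P2)] If $v_j\to v$ in $C$, then each point of $N(v)$ is a limit of points of $N(v_j)$.
\item[(P3)] If $v\in C$ is tight, then $N(v)\cap\Pi(v)=\gamma_v(\RR)$. Hence, for each $R$, the sets $\phi_t(N(v)\cap B(\gamma_v(-t),R))$ accumulate only on $\gamma_v([-R,R])$ as $t\to\infty$.
\item[(P4)] If $v\in C$ is tight, the map $z\mapsto V(z,v^+)^-$ is injective on a neighborhood of $\pi v$ in $H(v)$.
\end{itemize}
Property (P2) follows from Lemma~\ref{lem:slab}(b). In (P3), any accumulation point lies on a geodesic parallel to $\gamma_v$. For (P4), let $z$ be close to $\pi v$. Then $w=V(z,v^+)$ has rank $k+1$, so $Y(w)$ and $S(w)$ agree in $B(z,r)$. A nearby point of $H(v)$ with the same backward endpoint therefore lies in $S(w)$, where $p$ is injective.

The next lemma says that slabs cannot separate while their angle is small.

\begin{lemma}\label{lem:persist}
There is $\theta>0$ with the following property. Let $\xi,\zeta\in\partial X$, and let $c$ be a path along which $V(c(s),\xi)\in Z_r$ and $\angle_{c(s)}(\xi,\zeta)\le\theta$. If $V(c(0),\zeta)\in Z_{r/2}$, then $c$ stays in the slab of this vector, at depth at least $r/2$.
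\end{lemma}

\begin{proof}
The function $\rho$ is uniformly continuous on $Z_{r/2}$. So for small $\theta$, a vector of $Z_{r/2}$ making an angle at most $\theta$ with a vector of $Z_r$ has depth greater than $r/2$. The parameters $s$ for which the conclusion holds thus form an open and closed set.
\end{proof}

Steps 2--4 prove the following statement, which contains the first assertion of Theorem~\ref{thm:rigid}.

\begin{proposition}\label{prop:split}
There is a nonempty closed set $C_0\subset C$, invariant under $\Gamma$ and the flow, such that the following hold for $v\in C_0$. The core $N(v)$ is totally geodesic. Its open $r$-neighborhood is a Riemannian product $N(v)\times B$, where $B$ is the $r$-ball about $\pi v$ in $S(v)$. Every unit vector $u$ tangent to $N(v)$ belongs to $C_0$, and $S(u)$ is orthogonal to $N(v)$.
\end{proposition}

If $d=0$, then $\Omega$ is the interior of a single strip, and it is also a maximal slab for the opposite direction. We can take $C_0=C$. So assume that $d\ge1$.

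\step{Step 2: A tight vector with dense orbit.} Call a subset of $C$ \emph{saturated} if, together with $v$, it contains $V(z,v^+)$ for all $z\in N(v)$. Since $C/\Gamma$ is compact, there is a minimal nonempty closed $\Gamma$-invariant saturated set $C_0$. By (P2), the closure of a saturated set is saturated. So the saturation of any $\Gamma v\subset C_0$ is dense in $C_0$.

Let $O,O'$ be nonempty, relatively open, $\Gamma$-invariant subsets of $C_0$. By (P2) and compactness, there is $R$ such that for every $v\in C_0$ we have $V(z,v^+)\in O$ for some $z\in N(v)\cap B(\pi v,R)$. Apply this to $f_{-t}v$, where $v\in O'$ is tight. By (P3) we obtain arbitrarily long orbit segments from $O$ to $O'$. By Baire's theorem, a residual set of vectors in $C_0$ have both limit sets equal to $C_0$ modulo $\Gamma$.

The tight vectors form a dense $G_\delta$ subset of $C_0$, because $S$ is continuous while $Y$ and the rank are upper semicontinuous. For each $\eta\in\partial X$, the closed set $\{v\in C_0\mid v^-=\eta\}$ has empty interior, by (P3) and $d\ge1$. Only countably many points of $\partial X$ are endpoints of axes of elements of $\Gamma$. We can therefore fix a tight $v_0\in C_0$ such that both its limit sets are $C_0$ modulo $\Gamma$ and $v_0^-$ is not an endpoint of an axis. Write
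\[
x_0=\pi v_0,\quad\gamma=\gamma_{v_0},\quad\xi=v_0^+,\quad\eta=v_0^-,\quad H=H(v_0).
\]
Lemma~\ref{lem:vis} applies to $\xi$ and to all its $\Gamma$-translates.

\step{Step 3: Reversal of slabs.}

\begin{lemma}\label{lem:flip}
If $v\in C_0$, then $-v\in C_0$ and $S(-v)=S(v)$.
\end{lemma}

\begin{proof}
By density and continuity it suffices to treat $v_0$. Let $Z'$ be the set of $v\in Z_{r/2}$ for which $V(o(S(v)),v^+)\in C_0$. It is closed and invariant under $\Gamma$ and the flow. By (P1), it is enough to find a geodesic from $\xi$ to $\eta$ with tangent vectors in $Z'$.

\emph{(i) $H$ is not compact.} Otherwise the rays from $H$ to $\xi$ would stay within a fixed distance of $\gamma$. By forward recurrence of $v_0$ and (P2), every geodesic through $H$ towards $\xi$ would then be parallel to $\gamma$. This contradicts (P3), since $d\ge1$.

\emph{(ii) A second direction.} Choose $t_m\to\infty$ and $g_m\in\Gamma$ such that $g_mf_{-t_m}v_0\to v_0$. We claim that $g_m\xi\ne\xi$ for infinitely many $m$.

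Suppose that $g\in\Gamma\setminus\{1\}$ fixes $\xi$. Then $b_\xi$ is affine on an axis $\sigma$ of $g$, so $\sigma$ makes a constant angle with $\xi$. By Lemma~\ref{lem:vis} and (F1), $\xi$ is an endpoint of $\sigma$, say the attracting one. If $g'\in\Gamma$ also fixes $\xi$, then the elements $g^{-j}g'g^j$, $j\ge0$, move $\sigma(0)$ a bounded distance. So $g'$ commutes with a power of $g$, and it preserves the parallel set of $\sigma$. That set has compact sections by Lemma~\ref{lem:vis}. Thus if $g_m$ fixed $\xi$ for all large $m$, the points $g_m^{-1}x_0$ would stay at bounded distance from $\sigma$. They converge to $\eta$, contradicting the choice of $v_0$.

Fix $\xi'=g_l\xi\ne\xi$, with $l$ so large that $x_0$ has depth greater than $r/2$ in $g_l\Omega(v_0)$ and $\angle_{x_0}(\xi,\xi')<\theta$. Put $\zeta_m=g_m^{-1}\xi'\in\Gamma\xi$ and $x_m=\gamma(-t_m)$. For large $m$,
\begin{equation}\label{eqn:start}
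V(x_m,\zeta_m)\in Z',\qquad0<\angle_{x_m}(\xi,\zeta_m)<\theta.
\end{equation}
For fixed $t$ and $m\to\infty$, (F1) gives
\[
\angle_{x_0}(\xi,\zeta_m)\ge\angle_{\gamma(t-t_m)}(\xi,\zeta_m)\longrightarrow\angle_{\gamma(t)}(\xi,\xi').
\]
The last angle tends to $\pi$ as $t\to\infty$, by Lemma~\ref{lem:vis}. Hence $\zeta_m\to\eta$.

\emph{(iii) Propagation to infinity.} For $z\in H$ write $\eta(z)=V(z,\xi)^-$. By (F4) and (P3), any points $z\in H$ with $\eta(z)=\zeta_m$ tend to $x_0$ as $m\to\infty$. By (P4), there is at most one such point when $m$ is large, and by \eqref{eqn:start} it is not $x_0$. Remove it from $H$, and let $H_m$ be the component of $x_0$ in what remains. Since $H$ is a connected noncompact manifold without boundary and is closed in $X$, the set $H_m$ is unbounded.

Let $z\in H_m$, and join $x_0$ to $z$ by a path $c$ in $H_m$. Each $\eta(c(s))$ is joined to $\zeta_m$ by a geodesic, by Lemma~\ref{lem:vis}. By (F1) and Dini's theorem, there is $T\ge t_m$ such that the angle between $\xi$ and $\zeta_m$ is less than $\theta$ all along $\phi_{-T}\circ c$. Now travel backwards along $\gamma$ from $x_m$ to $\gamma(-T)$, then along $\phi_{-T}\circ c$, and then backwards along the geodesic through $z$. This path lies in $N(v_0)$, and the angle is less than $\theta$ throughout. By \eqref{eqn:start} and Lemma~\ref{lem:persist},
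\[
V(\phi_{-t}z,\zeta_m)\in Z'\quad\text{for all }t\ge T.
\]

We take three successive limits along subsequences. Letting $t\to\infty$ gives a geodesic from $\eta(z)$ to $\zeta_m$ with tangent vectors in $Z'$, by Lemma~\ref{lem:vis} applied to $\zeta_m$. Next let $z$ leave every compact subset of $X$ within $H_m$. Then $\eta(z)\to\xi$, by Lemma~\ref{lem:vis} applied to $\xi$. Since $\xi\ne\zeta_m$, we obtain such a geodesic from $\xi$ to $\zeta_m$. Finally, letting $m\to\infty$ and using (F4) gives one from $\xi$ to $\eta$.
\end{proof}

\step{Step 4: The splitting.} We use Bony's invariance theorem \cite[\S2]{Bo} in the following form. Let $K$ be a closed subset of a manifold and $W$ a smooth vector field. Suppose that $W\psi(w)=0$ whenever $\psi$ is smooth and $\psi|_K$ has a local maximum at $w$. Then integral curves of $W$ starting in $K$ stay in $K$. The hypothesis holds if each $W(w)$, $w\in K$, is a sum of vectors tangent at $w$ to $C^1$ submanifolds contained in $K$.

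By the \emph{tube} over a totally geodesic submanifold we mean the image of its open normal $r$-disc bundle under the exponential map. It is foliated by the images of the normal discs, which we call the fibers.

\begin{lemma}\label{lem:local}
Let $v\in C_0$ be tight. Then $\pi v$ has a neighborhood $N_0$ in $N(v)$ which is totally geodesic, and the tangent spaces to the fibers form a parallel distribution on the tube over $N_0$.
\end{lemma}

\begin{proof}
Put $x_1=\pi v$ and $H^-=H(-v)$. For $z\in H^-$ let $e(z)=V(z,v^-)^-$. Then $e(x_1)=v^+$, and $e$ is injective near $x_1$ by (P4).

\emph{(i) If $w\in C_0$ is close to $v$, then $w^+=e(z)$ for some $z$ close to $x_1$.} By (F1) and Lemma~\ref{lem:persist}, $V(\gamma_v(-t),w^+)\in Z_{r/2}$ for all $t\ge0$. By (F4) we obtain in the limit a geodesic from $v^-$ to $w^+$ with tangent vectors in $Z_{r/2}$. As $w\to v$, these geodesics accumulate only on geodesics in $\inte\Pi(v)$, by (F4) and (P1). So for $w$ close to $v$, the geodesic lies in the open set $\Omega(-v)$. Its strip in that slab meets $H^-$ at the required point $z$.

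\emph{(ii) Vertical motion in $C_0$.} Every $w\in C_0$ close to $v$ has rank $k+1$, so $T_{\pi w}S(w)=D(w)$. By Lemma~\ref{lem:flip}, $C_0$ contains the two $C^1$ submanifolds
\[
\{V(z,w^+)\mid z\in N(w)\},\qquad\{-V(z,w^-)\mid z\in N(-w)\}.
\]
Let $E(w)$ be the $d$-dimensional orthogonal complement of $D(w)$ in $w^\perp$. In horizontal and vertical components, the tangent spaces of these submanifolds at $w$ contain $(a,U^s_wa)$ and $(a,U^u_wa)$ respectively, for every $a\in E(w)$. Since $U^u_w-U^s_w$ maps $E(w)$ onto itself, their sum contains $\{0\}\times E(w)$.

By Lemma~\ref{lem:smooth}, there are smooth vertical vector fields $W_1,\dots,W_d$ near $v$ which span $\{0\}\times E(w)$ at each $w\in C_0$. For $x\in N(v)$ near $x_1$ and small $s\in\RR^d$, let $w(x,s)$ be the image of $V(x,v^+)$ under the time-one map of $\sum s_iW_i$. It has footpoint $x$, and it belongs to $C_0$ by Bony's theorem.

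By (i), $w(x,s)^+=e(z(x,s))$. The map $(x,s)\mapsto(x,z(x,s))$ into $N(v)\times H^-$ is continuous and injective. Since $\dim H^-=d$, it is open. So there are small neighborhoods $N_0\subset N(v)$ and $H_0\subset H^-$ of $x_1$ with
\[
V(x,e(z))\in C_0\quad\text{for all }x\in N_0,\ z\in H_0.
\]

\emph{(iii) The product structure.} Fix $z\in H_0$. Then $N_0$ is contained in the core of $V(x_1,e(z))$, and it is open in that core because the dimensions agree. So for $x\in N_0$, the geodesic of $u=V(x,e(z))$ stays in $N_0$ for a short time, and the sections of its strip are orthogonal to $N_0$. As $z$ varies, these vectors $u$ fill an open subset of the unit sphere of $T_xN_0$, by invariance of domain.

The manifold $N_0$ is $C^2$, since its normal spaces $\hat D(V(x,v^+))$ vary in a $C^1$ manner. Its second fundamental form vanishes on an open set of directions at each point. Hence $N_0$ is totally geodesic.

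The fiber over $x$ is the $r$-ball in $S(u)$ for each of the vectors $u$ above, so it is totally geodesic. At any point of this fiber, the unit vector parallel to $u$ in its strip is orthogonal to the fiber and projects to $u$. Thus the horizontal lift, which is linear, preserves length on an open set of directions and is an isometry. The projection of the tube to $N_0$ is therefore a Riemannian submersion with totally geodesic fibers. By O'Neill's formula \cite{ON}, a horizontal unit vector $a$ and a vertical unit vector $b$ span a plane of curvature $|A_ab|^2$, where $A$ is the integrability tensor. Nonpositive curvature gives $A=0$, so the vertical distribution is parallel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $N'$ be the open subset of $N(v_0)$ where $V(\cdot,\xi)$ has rank $k+1$. It is a $C^2$ submanifold by Lemma~\ref{lem:smooth}, and tight points are dense in it. By Lemma~\ref{lem:local} and continuity, $N'$ is totally geodesic. The fibers over any convex ball in $N'$ then form a smooth foliation, which is parallel on a dense set and hence everywhere.

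For $v\in C_0$, consider the following property. The exponential image of the $R$-ball in $(T_{\pi v}S(v))^\perp$ is totally geodesic, and the fibers form a parallel foliation of the tube over it. This property is closed in $v$. By (P3) and semicontinuity of the rank, $N(v_0)\cap B(\gamma(-t),R)\subset N'$ for large $t$, so $f_{-t}v_0$ has the property. By density of the backward orbit, it holds for every $v\in C_0$ and every $R$. Thus $N=\exp((T_{\pi v}S(v))^\perp)$ is complete and totally geodesic. By de Rham's local splitting theorem and simple connectedness of $N$, the tube over it is a product $N\times B$.

Let $u\in C_0$ be tangent to $N$, with $S(u)$ orthogonal to $N$. For $z$ in the tube, $D(V(z,u^+))$ contains the tangent space to the fiber. So the sections of $\Omega(u)$ are tangent to the fibers at tight points of the tube, and by continuity at all points of $\Omega(u)$ in the tube. The projection $p$ of this slab is therefore locally constant on $N\cap\Omega(u)$. It follows that $N\cap N(u)$ is open and closed in $N$, and so $N(u)=N$. In particular $N(v)=N$.

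Now take $v=v_0$, and apply this to the vectors $u=-V(z,\xi)$, $z\in N$, which lie in $C_0$ by Lemma~\ref{lem:flip}. By Lemma~\ref{lem:vis} and convexity of $N$, their forward endpoints are all the points at infinity of $N$ other than $\xi$. Since $C_0$ is saturated, it contains every unit tangent vector of $N(v_0)$, and the sections are orthogonal to $N(v_0)$. The same follows for every $v\in C_0$ by density of the orbit of $v_0$.
\end{proof}

\step{Step 5: A measure that orbits cannot approach.} Put
\[
K=\{v\in Z\mid r/3\le d(\pi v,o(S(v)))\le2r/3\}.
\]
We use the same letters for the projections of $C_0$ and $K$ to $SM$, which are disjoint compact subsets of $\Sing$. Let $\mu$ be an invariant measure on $C_0$, and let $\nu$ be the invariant measure on a regular closed geodesic. Choose an open set $O_\nu\supset\operatorname{supp}\nu$ whose closure misses $\Sing$, and an open set $O_K\supset K$ whose closure misses $C_0\cup\operatorname{supp}\nu$. We show that for a sufficiently small open set $O\supset C_0$, every orbit segment satisfies
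\begin{equation}\label{eqn:cross}
\EEE_T(w)(O_\nu)>0\quad\Longrightarrow\quad\EEE_T(w)(O)\le8\,\EEE_T(w)(O_K).
\end{equation}

Suppose that $f_{t_0}w\in O$ with $t_0\in[0,T]$. A lift of $\gamma_w$ then lies in one of the products $N(v)\times B$ at time $t_0$. Its component $y(t)$ in $B$ is a geodesic of small constant speed $\beta$. Writing $|y|$ for the distance to the center of $B$, we have $|y(t_0)|<r/3$. Let $J$ be the largest interval containing $t_0$ on which $|y|\le2r/3$. For $t\in J$, the vector $f_tw$ makes an angle $\arcsin\beta$ with a unit vector tangent to $N(v)\times\{y(t)\}$. By Proposition~\ref{prop:split}, that vector lies in $Z$, and it lies in $K$ when $|y(t)|\ge r/3$. So if $O$ is small enough, the orbit avoids $O_\nu$ during $J$, and it is in $O_K$ whenever $|y(t)|\ge r/3$.

If the orbit meets $O_\nu$ during $[0,T]$, then $\beta>0$, and $J\cap[0,T]$ contains an endpoint of $J$ as well as $t_0$. Between these two times the orbit spends at least $r/(3\beta)$ in $O_K$, while $|J|\le4r/(3\beta)$. Hence it is in $O_K$ for at least a quarter of $J\cap[0,T]$. Any compact set of times at which the orbit is in $O$ can be covered by finitely many such intervals, with multiplicity at most two. This proves \eqref{eqn:cross}.

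The open set
\[
\{\omega\in\MMM\mid\omega(O_\nu)>0,\ \omega(O)>1/3,\ \omega(\overline{O_K})<1/24\}
\]
contains $\frac12(\mu+\nu)$, and by \eqref{eqn:cross} it contains no empirical measure. This completes the proof of Theorem~\ref{thm:rigid}.\qed

\section{Applications}\label{sec:apps}

We prove Theorem~\ref{thm:examples}. By Theorems~\ref{thm:main} and~\ref{thm:spec}, it is enough to verify one of the conditions in Theorem~\ref{thm:spec}. In case (3), condition [R] is immediate.

\subsection{Isolated flats}
In case (1) we must check [H]. This is clear if $\pi_1(M)$ is hyperbolic. In the relatively hyperbolic case, every component of the Tits boundary of $X$ is a point or a round sphere \cite[Theorem 1.2.1]{HK}. The endpoints of a geodesic bounding a flat half-plane are at Tits distance $\pi$, so they are antipodal in such a sphere. Hence all such geodesics ending at a given $\xi$ are parallel. If they covered an open set, the interior of their parallel set would be a product region.

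\subsection{Analytic metrics}
For an analytic metric every flat strip extends to a flat plane, so the sets $Y(v)$ have no boundary. If [R] failed, Lemma~\ref{lem:exist} would give a slab with $\inte Y=Y$, and hence with $\Omega=X$. A whole leaf of $W^s$ would then lie in $\Sing$, contradicting (F5).

\section{Proofs of lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Normalize $G=b_{v^+}+b_{v^-}$ to vanish on $\gamma_v$. It is $C^2$, convex and nonnegative, and it vanishes on $\Pi(v)$. By (F2), the nullity of its Hessian at $z\in\Pi(v)$ is the rank of $V(z,v^+)$.

Given $z\in\inte\Pi(v)$ and another point $z'\in\Pi(v)$, prolong the segment from $z'$ to $z$ to a point $z''\in\Pi(v)$. The geodesic homothety $\Psi$ with center $z''$ that takes $z'$ to $z$ is a diffeomorphism, and $G\circ\Psi\le G$ by convexity. So $d\Psi$ maps the kernel of the Hessian at $z'$ into that at $z$. The rank is thus maximal at every interior point.
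\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
For $a\in w^\perp$, let $a(t)$ be its parallel translate along $\gamma_w$. The quadratic forms
\[
Q_{w,T}(a)=-\int_{-T}^T\langle R(a(t),\dot\gamma_w(t))\dot\gamma_w(t),a(t)\rangle\,dt
\]
are nonnegative and smooth in $w$, and their kernels decrease to $D(w)$ as $T\to\infty$. Fix $T$ with $\ker Q_{v,T}=D(v)$. Let $\hat D(w)$ be the spectral subspace of $Q_{w,T}$ belonging to its $\dim D(v)$ smallest eigenvalues. Near $v$ it is smooth and contains $D(w)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vis}]
Choose $t_j\to\infty$ and $g_j\in\Gamma$ with $g_jf_{t_j}v\to v$. For $\zeta\in X$, the angle increases to $\pi$. For $\zeta\in\partial X\setminus\{v^+\}$, it increases to some $\alpha>0$, and any limit point of $g_j\zeta$ makes the constant angle $\alpha$ with $\gamma_v$. If $\alpha<\pi$, the rays from $\gamma_v$ to that point would span a flat half-plane. So $\alpha=\pi$.

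By monotonicity, the convergence is uniform on $K$. Hence, for large $j$, the set $g_jK$ and the point $g_jv^+$ lie in the neighborhoods of $v^-$ and $v^+$ given by (F4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Liouville}]
Put $\ph=\ph^u$, take $\eps$ small, and work in $X$. Let $J(w,t)$ be the volume density at $\gamma_w(t)$ in polar coordinates about $\pi w$. Then $\partial_t\log J=\tr U(t)$, where $U(t)$ is the second fundamental form of the sphere of radius $t$. The difference $\Delta=U(t)-U^u_{f_tw}$ is nonnegative, and the Riccati equation gives $(\tr\Delta)'\le-(\tr\Delta)^2/(n-1)$. So $\tr\Delta\le(n-1)/t$. Since $\Phi(w,t)=-\int_0^t\tr U^u_{f_sw}\,ds+O(1)$, we obtain
\[
|\log J(w,s)+\Phi(v,t)|\le t\Var(\ph,\eps)+O(\log t)
\]
uniformly for $w\in B_t(v,\eps)$ and $s\in[t,t+2]$.

For a fixed footpoint $x=\pi w$, the corresponding points $\gamma_w(s)$ lie in a ball of radius $2+\eps$. If $d(x,\pi v)<\eps/4$, they cover $B(\gamma_v(t+1),\eps/4)$, by convexity of the distance. Integrating in polar coordinates and then over $x$ shows that the Liouville measure $m$ satisfies
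\[
|\log m(B_t(v,\eps))-\Phi(v,t)|\le t\Var(\ph,\eps)+O_\eps(\log t)
\]
for every $v$. Since $P(\ph^u)=0$ and $\eps$ may be decreased in \eqref{eqn:lowerG}, both Gibbs bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
(a) Let $x\in\Omega$ and $y\in Y\setminus\{p(x)\}$. The $1$-Lipschitz function $d(p(\cdot),y)$ increases at unit speed along a segment of the section having $x$ in its interior. It is therefore pinched at $x$ between two smooth functions, formed from the distances to the ends of that segment. So it is differentiable at $x$, with gradient tangent to the segment.

Distance functions give local coordinates on $\inte Y$. Hence $p$ is differentiable at $x$, and the adjoint of $d_xp$ is the derivative of $F_x(0,\cdot)$ at $p(x)$. This determines $F_x$. Continuity of $F_x$ follows from the Arzel\`a--Ascoli theorem, and so $(b_\xi,p)$ is a $C^1$ submersion with level sets orthogonal to the strips. If $H$ is a level set, the map $(z,t,y)\mapsto F_z(t,y)$ is a homeomorphism from $H\times\RR\times\inte Y$ onto $\Omega$. So $H$ is connected. It is closed in $X$ because the depth is a positive constant on it.

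(b) We have $p_j(x_j)=x_j$, so $Y_j$ and $p_j$ converge along a subsequence. The limit $Y$ has dimension $k$ and $x\in\inte Y$, because the depths are bounded below. Let $\Omega$ be the component of $p^{-1}(\inte Y)$ containing $x$. By (F6), any path in $\Omega$ starting at $x$ lies in $\Omega_j$ for large $j$. The strips through its endpoint subconverge to a strip for $p$, which is unique by (a).
\end{proof}

\begin{thebibliography}{CLMT}

\bibitem[Ba82]{Ba82} W. Ballmann, \emph{Axial isometries of manifolds of nonpositive curvature}, Math. Ann. \textbf{259} (1982).

\bibitem[Ba95]{Ba95} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

\bibitem[BBE]{BBE} W. Ballmann, M. Brin and P. Eberlein, \emph{Structure of manifolds of nonpositive curvature I}, Ann. of Math. \textbf{122} (1985).

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969).

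\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BK]{BK} M. Brin and A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[BCFT]{BCFT} K. Burns, V. Climenhaga, T. Fisher and D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem[CX]{CX} J. Cao and F. Xavier, \emph{A closing lemma for flat strips in compact surfaces of non-positive curvature}, preprint, 2008.

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972).

\bibitem[CT]{CT} V. Climenhaga and D. J. Thompson, \emph{Unique equilibrium states for flows and homeomorphisms with non-uniform structure}, Adv. Math. \textbf{303} (2016).

\bibitem[CTY]{CTY} V. Climenhaga, D. J. Thompson and K. Yamamoto, \emph{Large deviations for systems with non-uniform structure}, Trans. Amer. Math. Soc. \textbf{369} (2017).

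\bibitem[CLMT]{CLMT} D. Constantine, J.-F. Lafont, D. B. McReynolds and D. J. Thompson, \emph{Fat flats in rank one manifolds}, arXiv:1704.00857.

\bibitem[CLT]{CLT} D. Constantine, J.-F. Lafont and D. J. Thompson, \emph{The weak specification property for geodesic flows on CAT($-1$) spaces}, arXiv:1606.06253.

\bibitem[CS11]{CS11} Y. Coud\`ene and B. Schapira, \emph{Counterexamples in non-positive curvature}, Discrete Contin. Dyn. Syst. \textbf{30} (2011).

\bibitem[CS14]{CS14} Y. Coud\`ene and B. Schapira, \emph{Generic measures for geodesic flows on nonpositively curved manifolds}, J. \'Ec. polytech. Math. \textbf{1} (2014).

\bibitem[EH]{EH} P. Eberlein and J. Heber, \emph{A differential geometric characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES \textbf{71} (1990).

\bibitem[EKW]{EKW} A. Eizenberg, Y. Kifer and B. Weiss, \emph{Large deviations for $\ZZ^d$-actions}, Comm. Math. Phys. \textbf{164} (1994).

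\bibitem[HK]{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. \textbf{9} (2005).

\bibitem[Ki]{Ki} Y. Kifer, \emph{Large deviations in dynamical systems and stochastic processes}, Trans. Amer. Math. Soc. \textbf{321} (1990).

\bibitem[Kn]{Kn} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[Ma]{Ma} E. Mamani, \emph{Equilibrium measures of manifolds without conjugate points having visibility covering}, arXiv:2512.01290.

\bibitem[Me]{Me} P. Mella, \emph{Genericity of ergodic measures on non-positively curved manifolds with flat strips}, arXiv:2509.04916.

\bibitem[ON]{ON} B. O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. \textbf{13} (1966).

\bibitem[PS]{PS} C.-E. Pfister and W. G. Sullivan, \emph{Large deviations estimates for dynamical systems without the specification property. Application to the $\beta$-shifts}, Nonlinearity \textbf{18} (2005).

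\bibitem[Po]{Po} M. Pollicott, \emph{Closed geodesic distribution for manifolds of non-positive curvature}, Discrete Contin. Dyn. Syst. \textbf{2} (1996).

\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem[Yo]{Yo} L.-S. Young, \emph{Some large deviation results for dynamical systems}, Trans. Amer. Math. Soc. \textbf{318} (1990).

\end{thebibliography}

\end{document}
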